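\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tcolorbox}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\SD}{\mathrm{SD}}

\title{Dynamic Biconnectivity in Polylogarithmic Worst-Case Time,\\ and the Power of Smoothed Adversaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Smoothed analysis of dynamic graph algorithms (Meir and Paz, 2025) tests whether the inputs that slow an algorithm down reflect a real obstacle. We take up this question for connectivity problems. Holm, de Lichtenberg and Thorup (J.~ACM, 2001) gave polylogarithmic \emph{amortized} bounds for connectivity, minimum spanning forest, 2-edge connectivity and biconnectivity. The first three now have polylogarithmic bounds for every single update as well. For biconnectivity, all such bounds that we know of are polynomial.

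We show that slow updates are not inherent in biconnectivity, and that no noise in the input is needed to remove them. We give a fully dynamic algorithm that never errs and, with high probability, handles every operation in polylogarithmic time, even against an adaptive adversary. It maintains an explicit cycle basis in which each fixed edge lies on polylogarithmically many cycles in expectation. The cycles come from random walks whose number at each source has a heavy tail. No expander decomposition is used.

We then show what noise adds. If a constant fraction of the updates is random and the adversary is oblivious, connectivity takes $O((\log\log n)^2)$ amortized time, and the exact size of a maximum matching takes polylogarithmic time. The first bound proves the conjecture of Meir and Paz that an oblivious add/remove adversary is strictly weaker than an adaptive one.
\end{abstract}

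\tableofcontents

\section{Introduction}

A dynamic graph algorithm answers questions about an $n$-node graph while edges are inserted and deleted. Often such an algorithm is slow only on carefully built inputs, and one would like to know how seriously to take them. Meir and Paz~\cite{MP25} proposed smoothed analysis as a test: each adversarial update is kept with probability $p$ and is otherwise replaced by a random one.

Connectivity problems have two kinds of cost to put to this test. The first is the cost of a \emph{single} update. The algorithms of Holm, de Lichtenberg and Thorup~\cite{HDT01} take polylogarithmic amortized time, but one deletion can make them scan a large part of the graph. For connectivity, minimum spanning forest and 2-edge connectivity, a long line of work has removed these slow updates~\cite{KKM13,NSW17,MPG25,MPY26}. It has not reached \emph{biconnectivity}, the fourth problem of~\cite{HDT01}, which asks whether one node separates two given nodes.

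The second is the $\Omega(\log n)$ amortized cost of connectivity itself~\cite{PD06}. This cost survives noise if the adversary can see the noise, and disappears if an oblivious adversary can only flip edges~\cite{MP25}. The case of an oblivious adversary that adds and removes edges was left open. Both costs lead to the same question.

\begin{tcolorbox}[colback=blue!10,colframe=blue!30,halign=center]
How much randomness must the input contain to remove these costs?
\end{tcolorbox}

For the first cost, the answer is none. For the second, any constant fraction of random updates suffices, as long as the adversary does not see them.

\subsection{Dynamic graphs, with and without noise}

Throughout, \emph{worst-case time} is the time of a single operation, as opposed to amortized time.\footnote{In~\cite{MP25}, ``worst case'' refers to an input without noise. We call such an input \emph{adversarial}.} An \emph{adaptive} adversary sees the current graph and all answers given so far. It does not see the algorithm's coins or running times.

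The smoothed models of~\cite{MP25} have a parameter $p\in[0,1]$, and we write $q=1-p$. The adversary proposes an initial graph, and each node pair is independently resampled by a fair coin with probability $q$. Each proposed update is independently replaced, with probability $q$, by the flip of a uniformly random pair. An \emph{oblivious} adversary makes all its proposals in advance. It is a \emph{flip} adversary if it proposes pairs to flip, and an \emph{add/remove} adversary if it proposes pairs to add or to remove. The second kind can enforce the status of a pair without knowing it.

\subsection{Main results}

Table~\ref{tab:results} summarizes our bounds.

\begin{table}[h]
\centering\small
\begin{tabular}{lllll}
\toprule
Problem & Input & Measure & Previously & This work\\
\midrule
Biconnectivity & adversarial & worst-case & $n^{\Theta(1)}$ & $\polylog n$\\
Connectivity & oblivious add/remove & amortized & $\tilde O(\log n)$ & $O((\log\log n)^2)$\\
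Maximum matching & oblivious add/remove & worst-case & $n^{\Theta(1)}$ & $\polylog n$\\
\bottomrule
\end{tabular}
\caption{Upper bounds on the time per operation. The last two rows are for constant $p<1$; their previous bounds are those for adversarial inputs.}
\label{tab:results}
\end{table}

\subsubsection{Biconnectivity}

\begin{theorem}[informal]\label{thm:main-informal}
There is a fully dynamic algorithm for \textbf{biconnectivity} that is always correct and, with high probability, handles every update and query in $\polylog n$ time against an adaptive adversary. It reports a node separating two given nodes whenever one exists, and it maintains the number of blocks.
\end{theorem}

The formal statement is Theorem~\ref{thm:main}. It holds for every input, and hence in all three smoothed models for every $p$. The algorithm also answers connectivity and 2-edge connectivity queries, for which polylogarithmic worst-case bounds are already known~\cite{MPG25,MPY26}. It is randomized, and we have not optimized its exponent, which is $20$. A deterministic algorithm with such bounds remains open even for connectivity.

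\subsubsection{Hierarchy between the adversaries}

\begin{theorem}[informal]\label{thm:smooth-informal}
Let $\kappa=(\log n)/(1-p)$. Against either oblivious adversary, \textbf{connectivity} takes $O(\log^2\kappa)$ amortized update time and constant query time. The size of a \textbf{maximum matching} takes constant update time and $\poly(\kappa)$ query time.
\end{theorem}

For constant $0<p<1$, an adaptive adversary forces $\Omega(\log n)$ amortized update time for connectivity with constant query time~\cite[Section~5.2]{MP25}. Theorem~\ref{thm:smooth-informal} therefore separates the adaptive adversary from the oblivious add/remove one, as conjectured in~\cite{MP25}. The separation uses no hardness assumption. We do not claim that $O(\log^2\kappa)$ is tight.

\subsection{A technical overview of the biconnectivity algorithm}

Fix a spanning forest, and call the other edges \emph{chords}. A cycle basis determines the cut nodes of the graph in a simple local way. The fundamental cycles of the forest form a basis, but one deletion can destroy all of them. We need a basis in which few cycles pass through the deleted edge.

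No near-linear time algorithm is known that finds explicit cycles with polylogarithmic congestion on \emph{every} edge; see the discussion in~\cite{MPG25}. We observe that a weaker guarantee suffices. Our answers are determined by the graph, so the adversary learns nothing about our cycles. It is then enough that each \emph{fixed} edge has low congestion \emph{in expectation}.

\paragraph{Step 1: sampling short cycles (Section~\ref{sec:static}).}
We scan the chords in order and let random walkers drift along them. Suppose that two walkers from the same source stand at the two ends of a chord. Their routes then close a cycle through this chord and earlier ones.

An entropy argument shows that the two ends of most chords see similar distributions of sources. This does not yet make walkers meet, since the distributions may be spread over the whole graph. We therefore let each source emit at least $x$ walkers with probability about $1/x$. The expected number is only logarithmic. Still, however widely the distribution is spread, there is a constant probability that some source is heavy enough to reach both ends. Edges near a heavy source are highly congested, but a fixed edge is rarely near one.

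\paragraph{Step 2: a dynamic basis (Section~\ref{sec:dynamic}).}
We keep the chords in $O(\log n)$ levels, rebuilt at geometric rates. A deletion destroys a few cycles at each level, and their chords restart at the bottom. All cycles are cycles of the input graph, so rebuilding one level does not harm the higher ones. The costs of the levels therefore add up instead of multiplying.

\paragraph{Step 3: from cycles to cut nodes (Section~\ref{sec:bicon}).}
Two edges at a node $v$ lie in the same block exactly when they are linked by a chain of turns that basis cycles make at $v$. A cycle may make many turns, but all except a few are inside paths of the forest, where a top tree counts them implicitly. The others go to a second copy of the structure from Step~2.

\subsection{Related work}

\subsubsection{Dynamic connectivity problems}
The best published amortized bound for biconnectivity is $\tilde O(\log^2 n)$, by Holm, Nadara, Rotenberg and Soko{\l}owski~\cite{HNRS25}. Sparsification~\cite{EGIN97} gives polynomial worst-case bounds, and we know of no subpolynomial one for general graphs. With insertions only, polylogarithmic worst-case time is known even for triconnectivity~\cite{CR26}. Representing turns lazily in a top tree, with an explicit structure on the edges around each node, goes back to~\cite{HDT01}. So does the use of compressed forests within the logarithmic method of~\cite{BS80}.

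The closest works are those of Meierhans and Probst Gutenberg~\cite{MPG25} on connectivity, and of the same authors with Yeh~\cite{MPY26} on minimum spanning forest and 2-edge connectivity. Both rely on expander decompositions. We take two ideas from~\cite{MPG25}: an explicit low-congestion embedding can certify connectivity, and the edges released by a deletion can be treated as insertions, so that recourse is additive. The passage from expected to high-probability time is due to Bernstein, Forster and Henzinger~\cite{BFH21}.

\subsubsection{Cycles of low congestion}
Cycle bases of polylogarithmic congestion exist~\cite{FH21}. The optimal bound is $O(\log n)$~\cite{Kna26}, and it can be achieved in polynomial time~\cite{LPS26}. Short cycle decompositions~\cite{CGP18} and cycle covers~\cite{PY19} are related static objects. Pritchard and Thurimella~\cite{PT11} used the cycle space to find cut nodes. Our entropy argument adapts one used for random walks~\cite{BDKY15} and for the cut-matching game~\cite{KKOV07}. Drawing a scale from a geometric distribution also appears in local clustering~\cite{ST13}.

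\subsubsection{Random and smoothed inputs}
Dynamic graph algorithms on random inputs were studied in~\cite{AH98,HLS22}, and the smoothed models are from~\cite{MP25}. The previous connectivity bound in Table~\ref{tab:results} is from~\cite{HHKPT23}.

\section{Preliminaries}\label{sec:prelim}

The input graph $G$ is simple and has node set $[n]$. We work in the word RAM with $O(\log n)$-bit words. Cycles are simple, and we identify them with their edge sets. A cycle has an even number of edges in every cut. The \emph{cycle space} is the span of the cycles over $\mathbb F_2$.

Two edges are in the same \emph{block} if they are equal or lie on a common cycle; this is an equivalence relation. Two nodes are \emph{biconnected} if they lie on a common cycle. A \emph{spanning forest} has the same components as $G$. Node pairs are ordered lexicographically, and \emph{earlier} refers to this order.

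For distributions $x,y$ we write $\SD(x,y)=1-\sum_a\min\{x(a),y(a)\}$ for their statistical distance. Entropy is measured in nats, so Pinsker's inequality reads $\mathrm{KL}(x\|y)\ge2\,\SD(x,y)^2$.

\paragraph{Top trees.}
Up to two nodes of each tree in a forest may be declared \emph{external}. A \emph{boundary node} of a subtree is a node of it that is external or has a forest edge outside it. A \emph{cluster} is a subtree with at least one edge and at most two boundary nodes. If it has two, it is a \emph{path cluster}, and its \emph{path} is the path between them. A \emph{top tree} is a binary hierarchy of clusters. Its leaves are the edges, its root is the whole tree, and each other cluster is the union of two children that share one node.

\begin{fact}[\cite{AHLT05}]\label{fact:top}
Top trees of height $O(\log n)$ can be maintained under link, cut and expose, where expose makes one or two given nodes the external nodes of their tree. Each operation takes $O(\log n)$ worst-case time. It is carried out by $O(\log n)$ splits and joins of root clusters, together with the creation and destruction of leaves.

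In particular, in $O(\log n)$ time one can test whether two nodes are connected, add an integer to the values of all edges on a path, and find the first edge of minimum value on a path.
\end{fact}

\paragraph{Skeletons.}
Let $U$ be a set of non-isolated nodes of a forest $F$. Take the union of all paths of $F$ between nodes of $U$, and suppress the nodes outside $U$ that have degree two in it. The result, with any remaining nodes of $U$ kept as isolated nodes, is the \emph{skeleton} of $U$. It has fewer than $2|U|$ nodes. Its edges stand for internally disjoint paths of $F$, which we call \emph{segments}.

\begin{lemma}\label{lem:skeleton}
Given top trees for $F$, the skeleton of $U$ can be computed in $O(|U|\log n)$ time.
\end{lemma}
\begin{proof}
For each node of $U$, choose an incident edge and mark all clusters containing it. The marked leaves and the unmarked children of marked clusters partition the relevant trees into $O(|U|\log n)$ clusters. If an unmarked one contains a node of $U$, this node has an edge outside it and is therefore a boundary node. We may thus replace each unmarked path cluster in the partition by one edge between its boundary nodes, and drop the other unmarked clusters. Pruning and suppressing nodes in the resulting forest takes linear time.
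\end{proof}

\section{Sampling short cycles}\label{sec:static}

This section proves the static lemma on which the algorithm rests.

\begin{lemma}\label{lem:static}
Let a multigraph $H$ consist of a forest on at most $4k$ nodes and chords $g_1,\dots,g_k$, where $1\le k\le n^2/2$ and each chord has both ends in one tree. In $O(k\log^2n)$ expected time, one can select at least $k/68$ chords and give each selected $g_j$ a cycle through $g_j$, so that:
\begin{enumerate}
\item all other chords on this cycle have indices smaller than $j$;
\item the cycle has $O(\log^2n)$ edges;
\item each fixed edge of $H$ lies on $O(\log^3n)$ of the cycles in expectation.
\end{enumerate}
\end{lemma}

Let $L=\lceil2\ln n\rceil$, let $K$ be the least power of two with $K\ge176L$, and let $\delta=1/K$.

\subsection{The construction}

\paragraph{Pieces.}
Follow an Euler tour of each tree. List as \emph{items} the edge traversals and the chord ends, each end at the first visit to its node. There are at most $10k$ items in total. Cut each list into \emph{pieces} of $K$ consecutive items, the last one possibly shorter. A piece spans a subtree with at most $K$ edges and contains at most $K$ chord ends. Each forest edge lies in at most two pieces.

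A chord with both ends in one piece is \emph{short}. We select it and give it the cycle that it closes in the subtree of this piece.

The other chords form a loopless multigraph $Q$ on the pieces they touch, with maximum degree at most $K$. These pieces come from lists with more than $K$ items. Hence the number $\nu$ of vertices of $Q$ satisfies
\[
\nu\le20k/K\qquad\text{and}\qquad\ln\nu\le\ln(2k)\le L .
\]
If $Q$ is empty we are done, so assume that it is not.

\paragraph{Walkers.}
Let $h=\lceil\log_2(8\nu)\rceil$. A walker is \emph{young} as long as it has met fewer than $3K$ chords. One \emph{trial} is the following process, in which all choices are independent.

\begin{tcolorbox}[colback=white]
\begin{enumerate}
\item Each vertex $a$ of $Q$ draws $J_a\in\{0,\dots,h\}$ with $\Pr[J_a\ge i]=2^{-i}$. It creates $W_a=4\cdot2^{J_a}$ walkers with \emph{source} $a$.
\item Each walker chooses when to appear at its source. It appears at the beginning with probability $1/2$, right after any given chord at its source with probability $\delta/2$, and never with the remaining probability.
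\item Scan the chords of $Q$ by increasing index. For $g_j=\{u,v\}$:
\begin{enumerate}
\item If some young walker at $u$ and some young walker at $v$ have the same source, select $g_j$ and assign it one such pair.
\item Every walker at $u$ or $v$ \emph{meets} $g_j$. It vanishes with probability $\delta$, and otherwise moves to a uniformly random vertex of $\{u,v\}$.
\end{enumerate}
\end{enumerate}
\end{tcolorbox}

Step~2 is well defined because degrees are at most $K$. Note that $\E[W_a]=2h+4=O(\log n)$.

The routes of the two walkers assigned to $g_j$ form a walk in $Q$ from $u$ to $v$. It uses fewer than $6K$ chords, all with indices smaller than $j$. Join consecutive chord ends inside the subtrees of the pieces visited. This gives a walk in $H$ with $O(K^2)$ edges between the ends of $g_j$. Erasing its loops and adding $g_j$ gives a cycle with properties 1 and~2.

\subsection{Analysis}

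Let $x^j_u(a)$ be twice the probability that a given walker of source $a$ stands at $u$ just before $g_j$ is scanned. This quantity does not depend on $W_a$. Initially $x_u$ is the point mass $\mathbf 1_u$. Scanning $\{u,v\}$ changes only $x_u$ and $x_v$:
\begin{equation}\label{eq:rec}
x_u\leftarrow(1-\delta)z+\delta\mathbf 1_u,\qquad
x_v\leftarrow(1-\delta)z+\delta\mathbf 1_v,\qquad\text{where }z=\frac{x_u+x_v}{2}.
\end{equation}
Thus each $x^j_u$ is a probability distribution over the sources. Call $g_j=\{u,v\}$ \emph{good} if $\SD(x^j_u,x^j_v)\le1/2$.

\begin{claim}\label{clm:entropy}
At least $k/2$ chords are short or good.
\end{claim}
\begin{proof}
Write $\mathrm{Ent}$ for entropy. The potential $\sum_u\mathrm{Ent}(x_u)$ starts at $0$ and never exceeds $\nu L$. Consider the scan of $g_j=\{u,v\}$, and let $d_j=\SD(x_u,x_v)$. Both $x_u$ and $x_v$ are at distance $d_j/2$ from $z$, so Pinsker's inequality gives
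\[
2\,\mathrm{Ent}(z)-\mathrm{Ent}(x_u)-\mathrm{Ent}(x_v)=\mathrm{KL}(x_u\|z)+\mathrm{KL}(x_v\|z)\ge d_j^2 .
\]
By concavity, each new vector in~\eqref{eq:rec} has entropy at least $(1-\delta)\mathrm{Ent}(z)\ge\mathrm{Ent}(z)-\delta L$. The potential therefore changes by at least $d_j^2-2\delta L$. Summing over the chords of $Q$,
\[
\sum_jd_j^2\le\nu L+2\delta kL\le\frac{22kL}{K}\le\frac k8 .
\]
Hence at most $k/2$ chords have $d_j>1/2$.
\end{proof}

\begin{claim}\label{clm:select}
A trial selects each good chord with probability at least $1/17$.
\end{claim}
\begin{proof}
We first discard the old walkers. Let $m_u(i)$ be the part of the total mass of $x_u$ that comes from walkers that have met at least $i$ chords. Then $m_u(0)=1$, and initially $m_u(i)=0$ for $i\ge1$. For $i\ge1$, scanning $\{u,v\}$ sets both $m_u(i)$ and $m_v(i)$ to
\[
(1-\delta)\,\frac{m_u(i-1)+m_v(i-1)}{2}.
\]
By induction, $m_u(i)\le(1-\delta)^i$ at all times. Old walkers thus carry mass at most $e^{-3}<1/16$ at each vertex.

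Fix a good chord $g_j=\{u,v\}$. Define $y_u$ and $y_v$ like $x^j_u$ and $x^j_v$, but counting only young walkers, and let $o(a)=\min\{y_u(a),y_v(a)\}$. Then
\[
\sum_ao(a)\ge\frac12-\frac2{16}=\frac38 .
\]
The sources with $o(a)<1/(8\nu)$ contribute at most $1/8$, so the others contribute at least $1/4$.

Let $a$ be one of these other sources, and let $i$ be the least integer with $2^i\ge1/o(a)$. Then $0\le i\le h$ and $\Pr[J_a\ge i]\ge o(a)/2$. If $J_a\ge i$, the source has at least $4/o(a)$ walkers. Each of them is young and at $u$ with probability at least $o(a)/2$, so the probability that none is there is at most $e^{-2}$. The same holds for $v$. Hence $a$ has young walkers at both ends with probability at least
\[
\frac{o(a)}2\,(1-2e^{-2})\ge\frac{o(a)}4 .
\]
Different sources are independent, so $g_j$ is selected with probability at least $1-e^{-1/16}>1/17$.
\end{proof}

\begin{claim}\label{clm:congestion}
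In one trial, each fixed edge of $H$ lies on $O(\log^3n)$ cycles in expectation. A trial takes $O(k\log^2n)$ expected time.
\end{claim}
\begin{proof}
Just before any chord is scanned, the expected number of walkers at a vertex $u$ is
\[
\sum_a\E[W_a]\,\frac{x_u(a)}2=h+2 .
\]
Let $M_u$ count the occasions on which a walker standing at $u$ meets a chord. Then $\E[M_u]\le K(h+2)$.

Suppose that the route of an assigned walker visits $u$. The walker then meets a chord while standing at $u$, at the latest the chord to which it is assigned. Each walker is assigned to at most $3K$ chords, since it must be young. Including the short chords, at most $K+3KM_u$ cycles use the piece $u$. This is $O(\log^3n)$ in expectation. A piece outside $Q$ is used only by its at most $K$ short chords. A cycle through a forest edge uses one of the two pieces containing that edge, and a cycle through a chord uses the pieces of its ends. This proves the first statement.

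In expectation there are $O(\nu\log n)$ walkers and $O(k\log n)$ meetings. Each walker records its route. Step~3(a) takes time linear in the number of walkers at $u$ and $v$, by marking their sources in an array. Writing down one cycle takes $O(K^2)$ time.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:static}]
By Claims~\ref{clm:entropy} and~\ref{clm:select}, a trial selects at least $k/34$ chords in expectation, short ones included. It never selects more than $k$, so it selects at least $k/68$ with probability at least $1/68$. Repeat independent trials until this happens, and output the last one. The expected time and the expected congestion of each edge are at most $68$ times those in Claim~\ref{clm:congestion}.
\end{proof}

\section{A dynamic cycle basis}\label{sec:dynamic}

\begin{theorem}\label{thm:basis}
There is an always correct algorithm that, starting from the empty graph, maintains the following under edge insertions and deletions.
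\begin{enumerate}
\item A spanning forest $F$, determined by the update sequence alone and stored in top trees.
\item For each chord $g$, a cycle $Z_g$ through $g$ whose other chords are earlier than $g$. It is stored as a cyclic list of $O(\log^2n)$ chords and paths of $F$.
\end{enumerate}
Changes are announced one at a time. A cycle is removed before any of its edges is deleted or enters $F$.

For every fixed update sequence and every $t$, the $t$-th update takes $O(\log^9n)$ expected time. It adds and removes $O(\log^6n)$ cycles in expectation.
\end{theorem}

The cycles $Z_g$ form a basis of the cycle space. Indeed, their restrictions to the chords form a triangular matrix with ones on the diagonal, and the number of chords is the dimension of the space.

\subsection{The algorithm}

Let $D=\lceil\log_2n^2\rceil$. There are \emph{levels} $0,\dots,D$, each holding the cycles of some chords. We call $g$ the \emph{owner} of $Z_g$. During an update, the chords that have no cycle wait in a \emph{pool}. We also keep a counter modulo $2^D$, whose initial value $\sigma$ is uniformly random.

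\paragraph{Building a level.}
Compute the skeleton of the ends of the pooled chords. Apply Lemma~\ref{lem:static} to this skeleton and these chords, in lexicographic order and with fresh coins. The selected chords leave the pool, and their cycles form one \emph{layer} of the level. Repeat until the pool is empty.

Each round shrinks the pool by a constant factor. A level therefore has $O(\log n)$ layers, and a pool of $k$ chords is processed in $O(k\log^2n)$ expected time. Segments are internally disjoint and their inner nodes are not skeleton nodes, so each cycle expands to a cycle of $G$.

\paragraph{Finding the cycles through an edge.}
Each chord, and each segment of each layer, has a list of the current cycles that use it. For each of the $O(\log^2n)$ possible positions of a layer we keep a separate copy of $F$, with integer values on its edges. While the list of a segment is nonempty, the edges of that segment carry its index in this copy. All other edges carry $0$.

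Setting or erasing an index is one path addition. Thus the cycles through an edge are found in $O(\log^3n)$ time plus their number, and one cycle is added or removed in $O(\log^3n)$ time.

To \emph{release} an edge $e$ means to remove all cycles through $e$ and to put their owners, other than $e$ itself, in the pool.

\begin{tcolorbox}[colback=white]
\textbf{Insert $e$.} If $e$ joins two trees, link it. Otherwise put it in the pool. Then tick.

\smallskip
\textbf{Delete $e$.} Release $e$. If $e\in F$, cut it and look for the earliest pooled chord $f$ that joins the two new trees. If there is one, take it out of the pool, release it and link it. Then tick.

\smallskip
\textbf{Tick.} Increment the counter, and let $i\le D$ be maximal such that $2^i$ divides it. Remove all cycles of levels $0,\dots,i$ and put their owners in the pool. Build level $i$ from the pool.
\end{tcolorbox}

Links and cuts are applied to all copies of $F$. An edge is cut only after it has been released, so the paths of every current cycle are paths of the current forest. We store data only for nodes that have been touched, in balanced search trees. The empty graph thus needs no initialization.

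\subsection{Analysis}

\begin{claim}\label{clm:replace}
When a forest edge $e$ is deleted, the algorithm links the earliest chord of $G$ that joins the two new trees, if there is any.
\end{claim}
\begin{proof}
Let $f$ be this chord, and consider the cut around one of the two trees. The cycle $Z_f$ crosses this cut at $f$, so it crosses it again. Its other chords are earlier than $f$ and do not cross. The only forest edge that crosses is $e$. Hence $e\in Z_f$, and releasing $e$ puts $f$ in the pool.
\end{proof}

It follows that $F$ is always a spanning forest and does not depend on the coins. Each update ends with an empty pool, so both items of Theorem~\ref{thm:basis} hold. It remains to bound the costs. Fix the update sequence.

\begin{claim}\label{clm:release}
Conditioned on any value of $\sigma$, the releases of any one update remove $O(\log^5n)$ cycles in expectation.
\end{claim}
\begin{proof}
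The update releases at most two edges. By Claim~\ref{clm:replace}, both are determined by the update sequence. Let $e$ be one of them.

Given $\sigma$, the time at which each level was last built or emptied is fixed. Consider one position of a layer in this build, and condition on all coins used before that layer was sampled. The input $H$ of Lemma~\ref{lem:static} is now fixed, and $e$ belongs to at most one of its chords and segments. The layer was therefore created with $O(\log^3n)$ cycles through $e$ in expectation. It gains no cycles later. Summing over the $O(\log^2n)$ positions proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basis}]
Let $\rho=O(\log^5n)$, with $\rho\ge1$, bound the expected number of chords that enter the pool in one update before its tick. By Claim~\ref{clm:release}, this bound holds conditioned on any $\sigma$.

Suppose that the tick of update $t$ builds level $i<D$. The counter is then an odd multiple of $2^i$. So the tick $2^i$ updates earlier built a higher level and left levels $0,\dots,i$ empty, unless the sequence had not yet begun. The ticks in between touched only levels below $i$. Hence every chord processed now was inserted, or put in the pool by a release, during the last $2^i$ updates. There are at most $2^i\rho$ such chords in expectation. If $i=D$, there are at most $n^2\le2^D$ chords in all.

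Over the choice of $\sigma$, update $t$ builds level $i$ with probability at most $2^{-i}$. Its tick therefore processes at most
\[
\sum_{i=0}^D2^{-i}\cdot2^i\rho=O(\log^6n)
\]
chords in expectation. Each of them loses at most one cycle and gains one, in $O(\log^3n)$ expected time. The releases, the search for $f$, and the links and cuts cost less.
\end{proof}

\section{Biconnectivity}\label{sec:bicon}

\subsection{Cut nodes and turns}

A \emph{turn} at a node $v$ is a pair of distinct edges at $v$. Its \emph{count} is the number of cycles $Z_g$ that contain both edges. The \emph{turn graph} $\Lambda$ has a vertex $(v,a)$ for each edge $a$ and each end $v$ of $a$. It joins $(v,a)$ and $(v,b)$ when the turn $\{a,b\}$ has positive count.

\begin{lemma}\label{lem:turns}
Two edges $a,b$ at $v$ are in the same block if and only if $(v,a)$ and $(v,b)$ are connected in $\Lambda$.
\end{lemma}
\begin{proof}
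The edges of a turn with positive count lie on a common cycle. This gives one direction.

Conversely, let $a\ne b$ lie on a cycle $Z$, and write $Z$ as a sum of basis cycles. Restricted to the edges at $v$, this expresses $\{a,b\}$ as a sum of turns with positive counts. Let $S$ be the set of edges $a'$ such that $(v,a')$ is in the component of $(v,a)$. Each of these turns has zero or two edges in $S$, so $|S\cap\{a,b\}|$ is even. Hence $b\in S$.
\end{proof}

Let $s\ne t$ be connected, and let $P$ be the path between them in $F$. Any other node that separates $s$ from $t$ is an inner node of $P$. An inner node $v$ separates them exactly when its two neighbors on $P$ are disconnected in $G-v$, that is, when its two edges on $P$ are in different blocks.

By Menger's theorem, if $P$ has at least two edges, then $s$ and $t$ are biconnected exactly when there is no such node. If $P$ is one edge, they are biconnected exactly when it is not a bridge.

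An edge is a bridge exactly when no basis cycle contains it. We keep the number of basis cycles through each forest edge in one more copy of $F$, using path additions. By Fact~\ref{fact:top}, this finds the first bridge on $P$, and so also answers 2-edge connectivity queries.

\subsection{Maintaining the turn graph}

We cannot store $\Lambda$ explicitly, since one cycle may make a linear number of turns. We divide the turns between a top tree for $F$ and an explicit graph.

\paragraph{Held turns.}
A path cluster that is not a leaf has one or two children that are path clusters. In the first case it has the same path as that child. In the second case its path is the concatenation of their paths at their shared node $v$. We then say that the cluster \emph{holds} the turn that its path makes at $v$. Two properties follow.
\begin{itemize}
\item[(a)] The turns along the path of a cluster are exactly those held by it and by the descendants reached from it through path clusters.
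\item[(b)] A cluster that holds a turn at $v$ does not have $v$ as a boundary node, so it contains all forest edges at $v$. Hence at most one turn at $v$ is held at any time, and none is held while $v$ is external.
\end{itemize}

\paragraph{Explicit turns.}
The positive counts of the turns that are not held are stored in a search tree. These turns form a subgraph $\Lambda'$ of $\Lambda$ on the same vertex set. We maintain connectivity in $\Lambda'$ by a second instance of Theorem~\ref{thm:basis}, with independent coins and $n^2$ nodes.

When a join creates a cluster that holds a turn, we move the count of this turn into the cluster and delete its edge from $\Lambda'$, if present. We then set the \emph{flag} of the turn to $1$ if its two vertices are connected in $\Lambda'$, and to $0$ otherwise. When the cluster is split, we move the current count back, and insert the edge in $\Lambda'$ if the count is positive.

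Apart from this, turns at $v$ will enter or leave $\Lambda'$ only while $v$ is external. By (b), the part of $\Lambda'$ at $v$ does not change while a turn at $v$ is held, so the flag stays correct. Define the \emph{value} of a held turn as its count plus its flag. By Lemma~\ref{lem:turns},
\begin{equation}\label{eq:value}
\text{a held turn has value $0$}\iff\text{its two edges are in different blocks.}
\end{equation}

\paragraph{Cluster data.}
Each path cluster stores:
\begin{itemize}
\item the first and last edge of its path;
\item a pending amount, to be added to the counts of all turns along its path;
\item the minimum value along its path, the number of turns attaining it, and the first and last node where it is attained.
\end{itemize}
Each cluster also stores the number of turns of value $0$ that are held within it and do not lie along its path.

A split passes the pending amount to the turn that the cluster holds and to its children that are path clusters. By (a), this preserves all counts. A join computes the data from the two children and the new flag in constant time. Thus each link, cut or expose makes $O(\log n)$ operations on $\Lambda'$ and on the search tree.

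\paragraph{Adding or removing a cycle.}
For each path in the list of the cycle, expose its ends and add $\pm1$ to the pending amount of the root, adjusting its minimum. By (a), this updates all turns inside the path. It also reveals the first and last edge of the path.

For each node $v$ at which two consecutive members of the list meet, expose $v$. By (b), the turn of the cycle at $v$ is now explicit, and we change its count by $\pm1$. Altogether, a cycle costs $O(\log^3n)$ operations on $\Lambda'$.

An edge is linked, cut or deleted only when no cycle uses it. All its turns then have count zero.

\paragraph{Queries.}
Given connected nodes $s\ne t$, expose them. By (a) and~\eqref{eq:value}, a node separates them exactly when the minimum value along the root path is $0$. In that case we return the separating node closest to $s$.

It remains to count the blocks. By Lemma~\ref{lem:turns}, $\Lambda$ has $\sum_B|V(B)|$ components, where $B$ ranges over the blocks. The forest $F$ contains a spanning tree of each block, so this sum is $|F|$ plus the number of blocks.

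Held turns are at distinct nodes. Each one merges two components of $\Lambda'$ exactly when its flag is $0$ and its count is positive. Hence
\[
\#\text{blocks}=\#\text{components}(\Lambda')-\#\{\text{held turns of flag }0\}+\#\{\text{held turns of value }0\}-|F| .
\]
The first term is read from the size of the spanning forest of $\Lambda'$, and the second is a counter. The third is a sum over the root clusters, which we update whenever a root changes.

\subsection{Putting it all together}

\begin{theorem}\label{thm:main}
There is an always correct algorithm that, starting from the empty graph on $n$ nodes, supports edge insertions, edge deletions and the following queries:
\begin{enumerate}
\item whether $s$ and $t$ are connected, 2-edge connected, or biconnected;
\item for connected $s$ and $t$, the separating node and the separating bridge closest to $s$, if they exist;
\item the number of components and the number of blocks.
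\end{enumerate}
Against an adaptive adversary, each operation takes $O(\log^{18}n)$ expected time.

For every constant $c$ there is also an always correct version such that, on a sequence of at most $n^c$ operations, with probability at least $1-n^{-c}$ every operation takes $O(\log^{20}n)$ time.
\end{theorem}
\begin{proof}
Correctness was shown above. Consider first a fixed sequence of operations. By Theorem~\ref{thm:basis}, an update changes $O(\log^6n)$ cycles in expectation, and so makes $O(\log^9n)$ operations on $\Lambda'$ in expectation. A query makes $O(\log n)$ of them.

Condition on the coins of the first instance of Theorem~\ref{thm:basis}. This fixes the sequence of operations on $\Lambda'$, and which of them belong to each operation on $G$. Each takes $O(\log^9n)$ expected time over the coins of the second instance. The total is $O(\log^{18}n)$, and the remaining work is smaller. Lemma~\ref{lem:whp} gives the high-probability version.

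Finally, every answer is correct and is determined by the current graph. Once the coins of an adaptive adversary are fixed, together with any noise, the sequence of operations is fixed as well. It does not depend on our coins, so the same bounds apply.
\end{proof}

\section{Upper bounds for oblivious smoothed inputs}\label{sec:smooth}

\begin{theorem}\label{thm:smooth}
Let $q=1-p>0$, let $\kappa=(\log n)/q$, and let $c$ be a constant. Against an oblivious flip or add/remove adversary, the following hold after $\tilde O(n^2)$ preprocessing time. With probability at least $1-1/n$, all answers during the first $n^c$ updates are correct.
\begin{enumerate}
\item Whether the graph is connected can be maintained in $O(\log^2\kappa)$ amortized update time and constant query time.
\item The size of a maximum matching can be maintained in constant update time and $\poly(\kappa)$ query time.
\end{enumerate}
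\end{theorem}

An oblivious adversary needs about $r$ steps to visit $r$ pairs, and meanwhile the noise hits these pairs about $qr^2/n^2$ times. We show that this confines all obstacles to connectivity and to matchings to a few nodes of low degree.

\subsection{The adversary cannot keep many pairs empty}

Let $E_t$ be the edge set after $t$ updates, and let $\gamma=1/120$.

\begin{lemma}\label{lem:noise}
Fix a time $t$ and a set $R$ of $r\ge20$ pairs, and let $\mu=qr^2/n^2$. Then
\[
\Pr\bigl[|E_t\cap R|\le\gamma\mu\bigr]\le e^{-\gamma\mu}.
\]
\end{lemma}
\begin{proof}
Let $w=\lfloor r/20\rfloor\ge r/40$. Let $R'$ consist of the pairs of $R$ that the adversary does not name in the last $\min\{t,w\}$ updates. Its size $r'$ satisfies $r'\ge19r/20\ge19w$. Put $X_s=|E_s\cap R'|$, and note that $\mu\le qr/2$.

Suppose that $t<w$, and condition on the noise in the updates. By the initial resampling, the pairs of $R'$ are present at time $t$ independently, each with probability at least $q/2$. Hence
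\[
\E[2^{-X_t}]\le(1-q/4)^{r'}\le e^{-\mu/70}.
\]

Suppose now that $t\ge w$. Let $\mathcal A$ be the event that $X_s\le r'/8$ for all $s\in[t-w,t]$. If $\mathcal A$ fails, then $X_t>r'/8-w>\mu/8$. In this window only the noise changes $X_s$. With $N=\binom n2$, whenever $X_s\le r'/8$ we have
\[
\E\bigl[2^{-X_{s+1}}\mid\text{past}\bigr]
=2^{-X_s}\Bigl(1+\frac qN\Bigl(X_s-\frac{r'-X_s}2\Bigr)\Bigr)
\le2^{-X_s}\Bigl(1-\frac{5qr'}{16N}\Bigr).
\]
Therefore $\E[2^{-X_t}\mathbf 1_{\mathcal A}]\le\exp(-5qr'w/(16N))\le e^{-\mu/70}$.

In both cases, Markov's inequality gives $\Pr[X_t\le\gamma\mu]\le2^{\gamma\mu}e^{-\mu/70}\le e^{-\gamma\mu}$.
\end{proof}

Let $k_0=\lceil C\kappa\rceil$ for a sufficiently large constant $C=C(c)$, and let $k_1=\lceil64k_0/(\gamma q)\rceil=O(\kappa^2)$.

If $n<2k_1$, Theorem~\ref{thm:smooth} is immediate. Use the deterministic connectivity algorithm of~\cite{HDT01}, which takes $O(\log^2n)$ amortized time, and compute a matching from scratch at each query. So assume that $n\ge2k_1$, which implies $k_0<n/6$.

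\begin{lemma}\label{lem:structure}
With probability at least $1-1/n$, the following hold at all times $t\le n^c$.
\begin{enumerate}
\item Fewer than $k_1$ nodes have degree at most $4k_0$.
\item If $G-X$ has at least $|X|+2$ components, then all nodes of $G-X$ outside a largest component have degree less than $2k_0$ in $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider partitions $(A,X,B)$ of the nodes with $|A|=a\ge k_0$, $|X|\le6a$ and $|B|\ge n/4$. For each $a$ there are $n^{O(a)}$ of them. By Lemma~\ref{lem:noise}, the probability that at most $\gamma qa^2/16$ edges join $A$ to $B$ is at most
\[
e^{-\gamma qa^2/16}\le e^{-\gamma Ca(\log n)/16}.
\]
By a union bound, with probability at least $1-1/n$ every such partition has more edges than this at all times. Assume that this holds.

For item~1, suppose that a set $A$ of $k_1$ nodes has degrees at most $4k_0$, and take $X=\emptyset$. At most $4k_0k_1\le\gamma qk_1^2/16$ edges leave $A$, a contradiction.

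For item~2, let $s$ be the number of nodes of $G-X$ outside a largest component. Then $s>|X|$ and $n'=n-|X|\ge n/2$. We group the components into two sides. If the largest has at least $n'/3$ nodes, it forms one side. Otherwise we add components to one side until it has at least $n'/3$ nodes. Either way, the smaller side $A$ and the larger side $B$ satisfy
\[
|A|\ge\min\{s,n/6\},\qquad|B|\ge n/4,\qquad|X|\le6|A| .
\]
No edge joins $A$ to $B$, so $|A|<k_0$, and hence $s<k_0$. The nodes in question have degree less than $s+|X|<2k_0$.
\end{proof}

\subsection{The algorithms}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Keep adjacency lists, an adjacency matrix pointing into them, and a set $S$ of nodes. Initially $S$ contains the nodes of degree at most $3k_0$. A node enters $S$ when its degree drops below $2k_0$, and leaves when its degree exceeds $4k_0$. All of this takes constant time per update.

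We assume the event of Lemma~\ref{lem:structure}, so $|S|<k_1$. If $S$ ever reaches size $k_1$, the algorithm gives up. Let $G^*$ be $G$ with all edges added among the nodes outside $S$.

\paragraph{Connectivity.}
Apply item~2 of Lemma~\ref{lem:structure} with $X=\emptyset$. If $G$ is disconnected, all nodes outside $S$ lie in one component, so $G^*$ is disconnected too. It therefore suffices to maintain connectivity in the graph obtained by contracting all nodes outside $S$. This graph has at most $k_1$ nodes, and we represent its parallel edges by counters.

An update changes $O(1)$ of its edges, except when a node enters or leaves $S$, which changes $O(k_0)$ edges. Each such move is preceded by at least $k_0$ updates at that node since its previous move or since the start. The algorithm of~\cite{HDT01} thus takes $O(\log^2k_1)=O(\log^2\kappa)$ amortized time. We store the answer after each update.

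\paragraph{Matching.}
By the Tutte--Berge formula, the number of nodes left unmatched by a maximum matching is the maximum of $\mathrm{odd}(G-X)-|X|$ over node sets $X$, where $\mathrm{odd}$ counts components of odd size.

If this number is at most $1$, then both $G$ and $G^*$ have matchings of size $\lfloor n/2\rfloor$. Otherwise item~2 applies to a maximizing set $X$. Every node outside $S$ then lies in $X$ or in one component of $G-X$, so $G^*-X$ has the same components as $G-X$. In both cases, $G$ and $G^*$ have the same matching number.

Let $d$ be the least number of nodes of $S$ that a matching of $G$ leaves unmatched. The nodes outside $S$ form a clique in $G^*$, so the matching number of $G^*$ is $\lfloor(n-d)/2\rfloor$. To compute $d$, take the at most $4k_0k_1$ edges touching $S$, weight each by its number of ends in $S$, and find a maximum-weight matching. This takes $\poly(\kappa)$ time.
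\end{proof}

\appendix
\section{From expected time to high-probability time}

The following is a special case of the method of~\cite{BFH21}. We include the proof for completeness.

\begin{lemma}\label{lem:whp}
Suppose that an always correct algorithm handles each operation of every fixed sequence in expected time at most $\alpha$. For every constant $c$ there is an always correct algorithm with the following guarantee. On every fixed sequence of at most $T=n^c$ operations, with probability at least $1-n^{-c}$, it handles every operation in $O(\alpha\log^2n)$ time.
\end{lemma}
\begin{proof}
Run $\lceil2c\log_2n\rceil$ independent copies, each with its own queue of operations. On each operation, append it to all queues and run every copy for $b=4\alpha(\log_2T+2)$ steps. If no queue is then empty, keep running the copies until one is. Answer queries from a copy with an empty queue.

Suppose that a copy is still busy after its $b$ steps for operation $t$. Then for some $s\le t$, its last $s$ operations need more than $sb$ steps in total. Let $s'$ be the power of two with $s\le s'<2s$. The last $\min\{s',t\}$ operations need more than $s'b/2$ steps.

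For a fixed $s'$, Markov's inequality bounds the probability of this by $2\alpha/b$. There are at most $\log_2T+2$ values of $s'$. These events depend only on the coins of the copy, and their union has probability at most $1/2$. All copies are therefore busy with probability at most $n^{-2c}$. A union bound over $t$ completes the proof.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AH98} D.~Alberts and M.~Henzinger. Average-case analysis of dynamic graph algorithms. \emph{Algorithmica}, 1998.
\bibitem{AHLT05} S.~Alstrup, J.~Holm, K.~de Lichtenberg and M.~Thorup. Maintaining information in fully dynamic trees with top trees. \emph{ACM Trans.\ Algorithms}, 2005.
\bibitem{BDKY15} I.~Benjamini, H.~Duminil-Copin, G.~Kozma and A.~Yadin. Disorder, entropy and harmonic functions. \emph{Ann.\ Probab.}, 2015.
\bibitem{BS80} J.~Bentley and J.~Saxe. Decomposable searching problems I: static-to-dynamic transformation. \emph{J.~Algorithms}, 1980.
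\bibitem{BFH21} A.~Bernstein, S.~Forster and M.~Henzinger. A deamortization approach for dynamic spanner and dynamic maximal matching. \emph{ACM Trans.\ Algorithms}, 2021.
\bibitem{CR26} N.~I.~Christiansen and E.~Rotenberg. Deterministic incremental triconnectivity in $O(\log^2n)$ worst-case time. arXiv:2610.32721, 2026.
\bibitem{CGP18} T.~Chu, Y.~Gao, R.~Peng, S.~Sachdeva, S.~Sawlani and J.~Wang. Graph sparsification, spectral sketches, and faster resistance computation, via short cycle decompositions. FOCS 2018.
\bibitem{EGIN97} D.~Eppstein, Z.~Galil, G.~Italiano and A.~Nissenzweig. Sparsification: a technique for speeding up dynamic graph algorithms. \emph{J.~ACM}, 1997.
\bibitem{FH21} M.~Freedman and M.~Hastings. Building manifolds from quantum codes. \emph{Geom.\ Funct.\ Anal.}, 2021.
\bibitem{HLS22} M.~Henzinger, A.~Lincoln and B.~Saha. The complexity of average-case dynamic subgraph counting. SODA 2022.
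\bibitem{HDT01} J.~Holm, K.~de Lichtenberg and M.~Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. \emph{J.~ACM}, 2001.
\bibitem{HNRS25} J.~Holm, W.~Nadara, E.~Rotenberg and M.~Soko{\l}owski. Fully dynamic biconnectivity in $\tilde O(\log^2n)$ time. STOC 2025.
\bibitem{HHKPT23} S.-E.~Huang, D.~Huang, T.~Kopelowitz, S.~Pettie and M.~Thorup. Fully dynamic connectivity in $O(\log n(\log\log n)^2)$ amortized expected time. \emph{TheoretiCS}, 2023.
\bibitem{KKM13} B.~Kapron, V.~King and B.~Mountjoy. Dynamic graph connectivity in polylogarithmic worst case time. SODA 2013.
\bibitem{KKOV07} R.~Khandekar, S.~Khot, L.~Orecchia and N.~Vishnoi. On a cut-matching game for the sparsest cut problem. Technical report, UC Berkeley, 2007.
\bibitem{Kna26} K.~Knauer. Logarithmic basis number of graphs and regular matroids. arXiv:2609.02080, 2026.
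\bibitem{LPS26} Y.~Long, S.~Pettie and T.~Saranurak. Deterministic edge-fault-tolerant connectivity labeling schemes with nearly optimal label size. arXiv:2609.09031, 2026.
\bibitem{MPG25} S.~Meierhans and M.~Probst Gutenberg. Dynamic connectivity with expected polylogarithmic worst-case update time. arXiv:2510.08297, 2025.
\bibitem{MPY26} S.~Meierhans, M.~Probst Gutenberg and Y.-C.~Yeh. Dynamic connectivity, minimum spanning tree, and 2-edge connectivity with polylogarithmic worst-case update time. arXiv:2610.00491, 2026.
\bibitem{MP25} U.~Meir and A.~Paz. Smoothed analysis of dynamic graph algorithms. arXiv:2502.13007, 2025.
\bibitem{NSW17} D.~Nanongkai, T.~Saranurak and C.~Wulff-Nilsen. Dynamic minimum spanning forest with subpolynomial worst-case update time. FOCS 2017.
\bibitem{PY19} M.~Parter and E.~Yogev. Low congestion cycle covers and their applications. SODA 2019.
\bibitem{PD06} M.~P\u{a}tra\c{s}cu and E.~Demaine. Logarithmic lower bounds in the cell-probe model. \emph{SIAM J.~Comput.}, 2006.
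\bibitem{PT11} D.~Pritchard and R.~Thurimella. Fast computation of small cuts via cycle space sampling. \emph{ACM Trans.\ Algorithms}, 2011.
\bibitem{ST13} D.~Spielman and S.-H.~Teng. A local clustering algorithm for massive graphs and its application to nearly linear time graph partitioning. \emph{SIAM J.~Comput.}, 2013.
\end{thebibliography}

\end{document}
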